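\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ks}{\cK_{\rm scatt}}
\newcommand{\Kp}{\cK_{\rm pp}}
\newcommand{\Ir}{I_{\rm res}}
\newcommand{\It}{I_{\rm th}}
\newcommand{\Wr}{{\rm Wr}}
\newcommand{\p}{\partial}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
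\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
\title[Asymptotic completeness on the Kerr metric]{Asymptotic completeness for the massive Klein-Gordon equation on the Kerr metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for the massive Klein-Gordon equation outside every rotating subextremal Kerr black hole, for all masses of the field outside a countable set. Neither the frequency nor the angular momentum of the field is restricted. The charge space is the direct sum of the closed span of the growing and decaying modes and of the common range of the wave operators, on which the evolution is uniformly bounded. In the energy space the corresponding bound is false: exactly half an azimuthal derivative is lost.
\end{abstract}
\maketitle

\section{Introduction}
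\subsection{Introduction}
A scattering theory is \emph{asymptotically complete} if it accounts for all solutions: up to a superposition of eigenmodes, every solution should look like a free wave at large times and should depend continuously on this free wave. For a massive scalar field on the Schwarzschild metric this was proved by Bachelot \cite{Ba}, following work of Dimock and Kay \cite{DK}.

When the black hole rotates, the conserved energy of a scalar field is indefinite and waves can be amplified. This is \emph{superradiance}. It does not affect Dirac fields, for which see H\"afner-Nicolas \cite{HN}. H\"afner \cite{Ha} obtained asymptotic completeness for the Klein-Gordon equation on the Kerr metric for fixed azimuthal number, after removing the superradiant modes. Georgescu, G\'erard and H\"afner \cite{GGH1} included these modes on the De Sitter Kerr metric, for slow rotation and fixed azimuthal number. Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS2} treated the massless field on every subextremal Kerr metric, for all azimuthal numbers at once.

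The last two results rest on mode stability, see \cite{Dy,Wh,SR2}, and Hintz \cite{Hi} for a recent extension in the De Sitter Kerr case. For massive fields on the Kerr metric mode stability is false: Shlapentokh-Rothman \cite{SR1} constructed exponentially growing solutions for an open set of masses. We know of no published completeness result for this equation which includes the superradiant frequencies. Let us point out three differences with the cases mentioned above:
\begin{itemize}
\item[--] the potential has a long range attractive tail. Non real eigenvalues may accumulate at the thresholds $\pm\mu$, where $\mu$ is the mass of the field, and the resolvent cannot be continued across these points;
\item[--] massive particles have stable bound orbits of arbitrarily large angular momentum. Waves concentrated on them are trapped \emph{and} can be superradiant, so that the principle that superradiant frequencies are not trapped, which underlies \cite{DRS1,DRS2}, fails;
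\item[--] a wave on such an orbit has bounded energy, but arbitrarily large energy once it has tunnelled to the horizon. As a consequence there is no uniform scattering theory in the energy spaces of \cite{GGH1,DRS2}.
\end{itemize}
We show in this paper that a complete and uniform theory nevertheless exists in the \emph{charge space}, which is locally $H^{1/2}\oplus H^{-1/2}$ and was used for abstract Klein-Gordon equations in \cite{GGH2}. The main point is a bound on the wave operators which is uniform in the angular momentum. At the trapped superradiant frequencies we obtain it by averaging the energy over a time which is exponentially long in the angular momentum, but still much shorter than the tunnelling time.

\subsection{The Klein-Gordon equation on the Kerr metric}
Fix $0<a<M$ and $\mu>0$. In Boyer-Lindquist coordinates set
\[
\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-),\quad \rho^2=r^2+a^2\cos^2\theta,\quad \sigma^2=(r^2+a^2)^2-a^2\Delta\sin^2\theta,
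\]
\[
\gamma=\frac{\sigma^2}{\Delta},\qquad \Omega=\frac{2Mar}{\sigma^2},\qquad \varpi=r_+^2+a^2,\qquad \Omega_+=\frac a\varpi ,
\]
with $r_-<r_+$. Let $\Sigma=\,]r_+,\infty[\,\times S^2$ and $\cH=L^2(\Sigma,\gamma\,dr\,dS)$, where $dS$ is the round measure. The Klein-Gordon equation of mass $\mu$ reads
\begin{equation}\label{KG}
(i\p_t-k)^2\psi=h_0\psi,\qquad k=\Omega D_\varphi,
\end{equation}
where $D_\varphi=-i\p_\varphi$ and $h_0>0$ is the Friedrichs extension of the form
\[
h_0[\psi]=\int_\Sigma\Big(\Delta|\p_r\psi|^2+|\p_\theta\psi|^2+\frac{\rho^4}{\sigma^2\sin^2\theta}|\p_\varphi\psi|^2+\mu^2\rho^2|\psi|^2\Big)dr\,dS .
\]
The Cauchy data $u=(\psi,(i\p_t-k)\psi)$ evolve by
\[
U(t)=e^{-itH},\qquad H=\begin{pmatrix}k&1\\h_0&k\end{pmatrix},
\]
and the \emph{charge} $q(u,v)=(u_0|v_1)+(u_1|v_0)$ is conserved. Let $h_0^{-\tau}\cH$ be the completion of $D(h_0^\tau)$ for the norm $\|h_0^\tau\cdot\|$. The \emph{energy space}, its adjoint with respect to $q$, and the \emph{charge space} are
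\[
\cE=h_0^{-1/2}\cH\oplus\cH,\qquad \cE^*=\cH\oplus h_0^{1/2}\cH,\qquad \cK=h_0^{-1/4}\cH\oplus h_0^{1/4}\cH .
\]
The form $q$ identifies $\cK$ with its own adjoint. We call \emph{sector $m$} the subspace where $D_\varphi=m\in\Z$. A \emph{mode} is a generalized eigenvector of $H$ in some sector of $\cK$, for a non real eigenvalue. Let $\Kp$ be the closed span of all modes and let
\[
\Ks=\{u\in\cK:\ q(v,u)=0\ \text{ for all }v\in\Kp\}.
\]

\subsection{Results}
A \emph{cloud} is a non zero solution $e^{-im\Omega_+t}w$ of \eqref{KG}, with $w$ in the sector $m$, smooth up to $r=r_+$ and exponentially decreasing at infinity. We assume
\begin{equation}\tag{M}\label{M}
\mu\notin\Omega_+\Z,\ \text{ and there is no cloud of mass }\mu .
\end{equation}
This excludes only countably many masses. Indeed, for fixed $m$ an integration by parts shows that clouds of different masses are orthogonal in $L^2(\Sigma,\rho^2dr\,dS)$.

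To describe the free waves we set, for a frequency $\omega\in\R$,
\[
s=\frac1{r_+-r_-}\log\frac{r-r_+}{r-r_-},\qquad \nu=\omega-\Omega_+D_\varphi,\qquad K_+=\varpi\nu,
\]
and, if $|\omega|>\mu$,
\[
\kappa=\sgn(\omega)\sqrt{\omega^2-\mu^2},\qquad \vartheta=\kappa r+\frac{M(2\omega^2-\mu^2)}{\kappa}\log r .
\]
The logarithm in $\vartheta$ is the Dollard correction. The space of scattering data is
\[
\cF=L^2(\R_\omega\times S^2)\oplus L^2(\{|\omega|>\mu\}\times S^2)\ni\alpha=(\alpha^H,\alpha^\infty),
\]
with the form $[\alpha,\beta]=(\alpha^H|\sgn(\nu)\beta^H)+(\alpha^\infty|\sgn(\omega)\beta^\infty)$. Let $Y_{\ell m}(\omega)$, $\ell\ge|m|$, be the spheroidal harmonics of Sect.~\ref{sec3}. Let $\cD$ be the dense subspace of $\cF$ made of the finite sums $\sum\alpha_{\ell m}(\omega)Y_{\ell m}(\omega)$, where $\alpha_{\ell m}\in C_0^\infty$ vanishes near $\pm\mu$ and $m\Omega_+$. Let $\chi_-(r)$ and $\chi_+(r)$ be smooth cut-offs to neighborhoods of the horizon and of infinity. For $\alpha\in\cD$ we denote by $J_t^\pm\alpha$ the Cauchy data at time $t$ of the \emph{asymptotic profile}
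\[
\frac1{\sqrt{4\pi}}\int e^{-i\omega t}\Big(\chi_-\frac{e^{\mp iK_+s}}{|K_+|^{1/2}}\,\alpha^H(\omega)+\chi_+\frac{e^{\pm i\vartheta}}{|\kappa|^{1/2}\,r}\,\alpha^\infty(\omega)\Big)d\omega .
\]

\begin{theorem}\label{main}
Let $0<a<M$ and assume \eqref{M}. There exists $C=C(M,a,\mu)$ such that the following holds.
\begin{enumerate}
\item[i)] There are linear maps $W_\pm:\cF\to\cK$ with $C^{-1}\|\alpha\|\le\|W_\pm\alpha\|_\cK\le C\|\alpha\|$ and
\[
\lim_{t\to\pm\infty}\|U(t)W_\pm\alpha-J_t^\pm\alpha\|_\cK=0,\qquad\alpha\in\cD .
\]
They satisfy $U(t)W_\pm=W_\pm e^{-it\omega}$ and $q(W_\pm\alpha,W_\pm\beta)=[\alpha,\beta]$.
\item[ii)] One has $\Ran W_+=\Ran W_-=\Ks$, and $\cK=\Ks\oplus\Kp$ as a topological direct sum. In particular the scattering operator $W_+^{-1}W_-$ is an isomorphism of $\cF$.
\item[iii)] If $u\in\Ks$, then $\|U(t)u\|_\cK\le C\|u\|_\cK$ for all $t\in\R$. If $u\in\cK\setminus\Ks$, then $\|U(t)u\|_\cK$ grows exponentially in at least one direction of time.
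\end{enumerate}
\end{theorem}

If $\Pi$ is the projection on $\Ks$ along $\Kp$, it follows that $W_\pm\alpha=\lim_{t\to\pm\infty}U(-t)\Pi J_t^\pm\alpha$ for $\alpha\in\cD$. Our second result shows that $\cK$ cannot be replaced by $\cE$.

\begin{theorem}\label{energy}
Under the same hypotheses:
\begin{enumerate}
\item[i)] $\sup_t\|U(t)u\|_\cE\le C\big(\|u\|_\cE+\|\jap{D_\varphi}^{1/2}u\|_\cK\big)$ for $u\in\Ks$.
\item[ii)] For every large $m$ there is $u_m\in\Ks\cap\cE$ in the sector $m$, containing only non superradiant frequencies, such that
\[
\|u_m\|_\cE+\|u_m\|_\cK\le C,\qquad \liminf_{t\to\pm\infty}\|U(t)u_m\|_\cE\ge C^{-1}m^{1/2}.
\]
\item[iii)] There is $u\in\Ks\cap\cE$ such that $\|U(t)u\|_\cE\to\infty$ as $t\to\pm\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not treat the masses excluded by \eqref{M}, and we do not claim that the modes form a basis of $\Kp$.
\end{remark}

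\subsection{Plan of the paper}
\begin{itemize}
\item[--] Sect.~\ref{sec2} contains the basic facts on $H$, most of them adapted from \cite{GGH1}, and estimates for energies localized in the two ends.
\item[--] In Sect.~\ref{sec3} we study the radial equation. We exclude real resonances, also at the thresholds, and prove estimates which are uniform in $\ell$ and $m$.
\item[--] The wave operators are constructed on $\cD$ in Sect.~\ref{sec4}, and bounded in Sect.~\ref{sec5}.
\item[--] Completeness is shown in Sect.~\ref{sec6}. The eigenvalues near $\pm\mu$ are handled by a Phragm\'en-Lindel\"of argument, which does not require locating them.
\item[--] Thm.~\ref{energy} is proved in Sect.~\ref{sec7}.
\end{itemize}

\section{Background on the Klein-Gordon operator}\label{sec2}
\subsection{Notations}
\begin{itemize}
\item[--] We write $A\lesssim B$ if $A\le CB$, and $A\simeq B$ if $A\lesssim B\lesssim A$. Unless stated otherwise, constants do not depend on $m,\ell,\omega,t$.
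\item[--] We work in one sector at a time. Complex conjugation exchanges $(m,\omega)$ and $(-m,-\omega)$, so we assume $m\geq0$ unless stated otherwise.
\item[--] Using \eqref{M} we fix $\delta>0$ such that $|\mu-m\Omega_+|>8\delta$ for all $m\in\Z$.
\item[--] If $\psi(t)$ takes its values in a Banach space, we set $\tn\psi=\sup_t\|\psi(t)\|$. Suppose that $\tn\psi<\infty$ and that the frequencies of $\psi$ lie in an interval $I$ of center $\omega_I$ and length $|I|\le4\delta$. Then
\begin{equation}\label{bern}
\tn{(i\p_t-\omega_I)\psi}\le\tfrac12|I|\,\tn\psi,\qquad \tn{b(i\p_t)\psi}\lesssim\|b\|_{C^2(I+[-\delta,\delta])}\tn\psi,\qquad\tn\psi\lesssim\|\psi\|_{L^2(\R_t)} .
\end{equation}
The first estimate is Bernstein's inequality. The other two follow by writing $b(i\p_t)\psi$ and $\psi$ as convolutions in $t$.
\end{itemize}
We will use that $\p_s=\Delta\p_r$, $\gamma\,dr=\sigma^2ds$, $\gamma\simeq r^4/\Delta$ and
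\begin{equation}\label{form}
h_0[\psi]\simeq\int\big(\Delta|\p_r\psi|^2+|\nabla_{S^2}\psi|^2+r^2|\psi|^2\big)dr\,dS .
\end{equation}
Moreover $0<\Omega<\Omega_+$ on $\Sigma$, $\Omega_+-\Omega=O(\Delta)$ at the horizon and $\Omega=O(r^{-3})$ at infinity. Finally $\cK$ is the interpolation space $[\cE,\cE^*]_{1/2}$, and $\|u\|_\cK^2\le\|u\|_\cE\|u\|_{\cE^*}$.

\subsection{Dynamics and resolvent}
By \eqref{form}, multiplication by $b$ is bounded on $h_0^{-1/2}\cH$ if $b$, $\Delta^{1/2}\p_rb$ and $\nabla_{S^2}b$ are bounded. By duality and interpolation it is then bounded on $h_0^\tau\cH$ for $|\tau|\le\frac12$. Thus in each of the spaces $\cE,\cK,\cE^*$ we have on the sector $m$
\begin{equation}\label{H0}
H=H_0+k,\qquad H_0=\begin{pmatrix}0&1\\h_0&0\end{pmatrix}\text{ selfadjoint},\qquad\|k\|\lesssim m .
\end{equation}

\begin{lemma}\label{group}
One has $\|U(t)\|\le e^{C|t|}$ on $\cE$, $\cK$ and $\cE^*$, with $C$ independent of $m$.
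\end{lemma}
\begin{proof}
We compute
\[
\Big|\frac d{dt}\|u\|_\cE^2\Big|=2|\Im(h_0\psi|k\psi)|\lesssim\int\big(\Delta^{1/2}|\p_r\psi|+|\p_\theta\psi|\big)|m\psi|\,dr\,dS\lesssim\|u\|_\cE^2 .
\]
The other two bounds follow from the conservation of $q$ and interpolation.
\end{proof}

Let $p(z)=h_0-(z-k)^2$ and $R(z)=(H-z)^{-1}$. The next lemma is a variant of \cite[Sect.~2]{GGH1}. The disc in its statement is the analogue of Howard's semicircle \cite{Ho}.

\begin{lemma}\label{resolvent}
On the sector $m$ of $\cE$ or $\cK$, $R(z)$ is meromorphic in $\C\setminus\R$, and the singular Laurent coefficients have finite rank. With $c=m\Omega_+/2$, the poles lie in the disc $|z-c|\le c$, and
\begin{equation}\label{poly}
\|R(z)\|\lesssim\big(\jap z+\jap m+|\Im z|^{-1}\big)^C\qquad\text{if }|z-c|^2\ge c^2+\mu^2/4 .
\end{equation}
\end{lemma}
\begin{proof}
For $v\in D(h_0)$ we have
\[
-\Im\big(\overline{(z-c)}\,(v|p(z)v)\big)=\Im z\,\big(h_0[v]-\|(k-c)v\|^2+|z-c|^2\|v\|^2\big).
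\]
Since $|k-c|\le c$ and $p(z)^*=p(\bar z)$, the operator $p(z)$ is invertible for non real $z$ outside the disc, with $\|p(z)^{-1}\|\le|z-c|\,|\Im z|^{-1}(|z-c|^2-c^2)^{-1}$.

For non real $z$ the operators $h_0-(z-m\Omega_+)^2$ and $h_0-z^2$ are invertible. Gluing their inverses near the horizon and near infinity gives an inverse of $p(z)$ modulo compact operators, because a bounded function which tends to $0$ at both ends is $h_0$-compact. By the analytic Fredholm theorem $p(z)^{-1}$ is finitely meromorphic in $\C\setminus\R$. With $y=z-k$ we have
\[
R(z)=\begin{pmatrix}(p^{-1}h_0-1)y^{-1}&p^{-1}\\ y\,p^{-1}h_0\,y^{-1}&y\,p^{-1}\end{pmatrix}.
\]
The identity $h_0p^{-1}=1+y^2p^{-1}$, its adjoint and interpolation bound $h_0^{1/2}p^{-1}h_0^{1/2}$. This proves the lemma in $\cE$. We pass to $\cE^*$ by duality and to $\cK$ by interpolation.
\end{proof}

\subsection{Localized energies}
We choose $r_1$ close to $r_+$ and $r_2$ large, such that for all $m$
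\begin{equation}\label{timelike}
\gamma(k-m\Omega_+)^2\le\frac{m^2\rho^4}{4\sigma^2}\ \text{ if }r\le r_1,\qquad \gamma k^2\le\frac{m^2\rho^4}{4\sigma^2}\ \text{ if }r\ge r_2 .
\end{equation}
We take $\chi_-=1$ near $r_+$, supported in $r\le r_1$, and $\chi_+=1$ for $r\geq r_2+1$, supported in $r\ge r_2$. Let $\chi_0=1-\chi_--\chi_+$. Let $\cI\subset\,]r_+,\infty[$ be a compact interval containing $\supp\chi_0$, and let $\|\cdot\|_\cI$ be the norm of $L^2(\cI\times S^2)$. We set
\[
c_-=m\Omega_+,\qquad c_0=i\jap m,\qquad c_+=i .
\]

\begin{lemma}\label{loc}
Let $\psi$ solve \eqref{KG} near $\supp\chi_j$, and let $u(t)$ be its Cauchy data.
\begin{enumerate}
\item[i)] Let $(\chi_j,c)=(\chi_-,m\Omega_+)$ or $(\chi_+,0)$, and
\[
E_j=\|(i\p_t-c)\chi_j\psi\|^2+h_0[\chi_j\psi]-\|(k-c)\chi_j\psi\|^2 .
\]
Then $\|(i\p_t-c)\chi_j\psi\|^2\le E_j\simeq\|\chi_ju\|_\cE^2$ and
\[
\Big|\frac{dE_j}{dt}\Big|\lesssim\int_\cI\|(i\p_t-c)\psi\|_{H^{1/2}(S^2)}\big(\|\p_r\psi\|_{H^{-1/2}(S^2)}+\|\psi\|_{H^{-1/2}(S^2)}\big)dr .
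\]
\item[ii)] For $j\in\{-,0,+\}$ one has $\|\chi_j(i\p_t-c_j)u\|_{\cE^*}\lesssim\|\chi_ju\|_\cE+\|\psi\|_\cI$.
\item[iii)] If $v=(v_0,v_1)$ is supported in $\supp\chi_0\cup\supp\chi_+$, then $\|v\|_{\cE^*}\lesssim\|v\|_\cE$. If it is supported in $r\le r_1$, then for either sign
\[
\|v\|_{\cE^*}\lesssim\|v_0\|+\|\Delta^{-1/2}(v_1\pm i\varpi^{-1}\p_sv_0)\| .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
i) By \eqref{timelike}, $\|(k-c)\chi_j\psi\|^2\le\frac14h_0[\chi_j\psi]$. The function $\chi_j\psi$ solves \eqref{KG} with the source $g=[h_0,\chi_j]\psi=-\gamma^{-1}(2\Delta\chi_j'\p_r\psi+(\Delta\chi_j')'\psi)$. The usual energy identity gives $|dE_j/dt|\le2|((i\p_t-c)\chi_j\psi|g)|$, and the factor $\gamma$ cancels in this scalar product.

ii) The two components of $\chi_j(i\p_t-c_j)u$ are
\[
\chi_ju_1+(k-c_j)\chi_j\psi,\qquad h_0\chi_j\psi-[h_0,\chi_j]\psi+(k-c_j)\chi_ju_1 .
\]
On $\supp\chi_j$ we have $\gamma|k-c_j|^2\lesssim m^2+r^2$. By \eqref{form}, $1_{\supp\chi_j}(k-c_j)$ is therefore uniformly bounded from $h_0^{-1/2}\cH$ to $\cH$, and from $\cH$ to $h_0^{1/2}\cH$. An integration by parts gives $\|h_0^{-1/2}[h_0,\chi_j]\psi\|\lesssim\|\psi\|_\cI$.

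iii) By \eqref{form} we have $h_0\gtrsim\Delta/r^2$, hence $\|h_0^{-1/2}g\|\lesssim\|r\Delta^{-1/2}g\|$. For $v_0$ supported in $r\le r_1$, an integration by parts in $s$ gives $\|h_0^{-1/2}\p_sv_0\|\lesssim\|v_0\|$.
\end{proof}

\section{The radial equation}\label{sec3}
\subsection{Jost solutions}
Carter's separation of variables reads
\[
\gamma p(z)=-\p_r\Delta\p_r-\frac{K^2}\Delta+\mu^2r^2+A(z),\qquad K=(r^2+a^2)z-am,
\]
\[
A(z)=-\Delta_{S^2}-2amz+a^2\mu^2+a^2(z^2-\mu^2)\sin^2\theta .
\]
For real $\omega$ the eigenvalues $\lambda_{\ell m}(\omega)$, $\ell\ge|m|$, of $A(\omega)$ on the sector $m$ are simple. We label them increasingly and choose normalized eigenfunctions $Y_{\ell m}(\omega)$ which are analytic in $\omega$. The $Y_{\ell m}(\mu)$ are the usual spherical harmonics. The function $e^{-i\omega t}f(r)Y_{\ell m}(\omega)$ solves \eqref{KG} if and only if
\begin{equation}\label{ode}
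\p_s^2f+Qf=0,\qquad Q=K^2-\Delta(\lambda+\mu^2r^2),\qquad\lambda=\lambda_{\ell m}(\omega).
\end{equation}
Here $Q$ is a polynomial in $r$ whose two leading terms are $(\omega^2-\mu^2)r^4+2M\mu^2r^3$, and $Q(r_+)=K_+^2$. For real $\omega$ the \emph{flux} $\Phi(f)=\Im(\bar f\p_sf)$ does not depend on $r$.

Let $f_H=e^{-iK_+s}(1+O(\Delta))$ be the Frobenius solution at the horizon. It is holomorphic in $\omega$ near $\R$, and $\Phi(f_H)=-K_+$. If $|\omega|<\mu$, let $f_\infty$ be a real solution which decreases exponentially at infinity. For $\omega\ge\mu$ we use the Liouville-Green theorem \cite[Ch.~6]{Ol} in the following form. Suppose that for $r\ge r_0$, with $r_0$ large,
\begin{equation}\label{LGhyp}
\Im Q\ge0,\qquad |Q|\gtrsim r^3,\qquad |r\p_rQ|+|r^2\p_r^2Q|\lesssim|Q| .
\end{equation}
Then the error control integral $\int_r^\infty|Q^{-1/4}\p_s^2Q^{-1/4}|\Delta^{-1}dr'$ is $O(r^{-1/2})$, and there is a solution with
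\begin{equation}\label{LG}
(f_\infty,\p_sf_\infty)=\big(Q^{-1/4}(1+O(r^{-1/2})),\ iQ^{1/4}(1+O(r^{-1/2}))\big)\exp\Big(i\int_{r_0}^rQ^{1/2}\frac{dr'}\Delta\Big).
\end{equation}
The constants depend only on those in \eqref{LGhyp}. The solution is given by a Volterra series, so it depends continuously on parameters for which \eqref{LGhyp} holds uniformly. This defines $f_\infty$ for $\omega\ge\mu$, continuously up to $\omega=\mu$, with $\Phi(f_\infty)=1$. For $\omega\le-\mu$ we take the complex conjugate of \eqref{LG}. We set $\Wr(\omega)=f_H\p_sf_\infty-f_\infty\p_sf_H$.

For $\omega\neq m\Omega_+,\pm\mu$, a solution of \eqref{ode} has \emph{incoming amplitudes} $\alpha$ and \emph{outgoing amplitudes} $\beta$, defined by
\begin{equation}\label{ampl}
\begin{aligned}
f&=|K_+|^{-1/2}\big(\alpha^He^{iK_+s}+\beta^He^{-iK_+s}\big)+O(\Delta),&&r\to r_+,\\
f&=|\kappa|^{-1/2}r^{-1}\big(\alpha^\infty e^{-i\vartheta}+\beta^\infty e^{i\vartheta}\big)+O(r^{-2}),&&r\to\infty .
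\end{aligned}
\end{equation}
If $|\omega|<\mu$ we only consider multiples of $f_\infty$ and set $\alpha^\infty=\beta^\infty=0$. In all cases
\begin{equation}\label{flux}
\Phi(f)=\sgn(\nu)\big(|\alpha^H|^2-|\beta^H|^2\big)=\sgn(\omega)\big(|\beta^\infty|^2-|\alpha^\infty|^2\big).
\end{equation}
If $\Wr\ne0$ there is exactly one solution with given $\alpha$, namely
\begin{equation}\label{formula}
f=\Wr^{-1}\big(b_1|K_+|^{1/2}\alpha^Hf_\infty+b_2\,\alpha^\infty f_H\big)\quad\text{with constants }|b_1|=|b_2|=2 .
\end{equation}

\subsection{Absence of real resonances}
The second part of the next proof is Whiting's argument \cite{Wh}, which was extended to real frequencies in \cite{SR2,AMPW,TdC}. We use it in the form of Petersen and Vasy \cite{PV}, who replace Whiting's transform by the Fourier transform. The sign on which it depends survives in the presence of a mass when $\omega\geq\mu$, threshold included.

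\begin{proposition}\label{nores}
Assume \eqref{M}. Then $\Wr(\omega)\ne0$ for all $\omega\in\R$ and all $\ell,m$.
\end{proposition}
\begin{proof}
Suppose that $f_H$ and $f_\infty$ are proportional. If $|\omega|<\mu$, comparing fluxes gives $\nu=0$, and we obtain a cloud. If $|\omega|\geq\mu$, it gives $\nu\ne0$. By symmetry we may then assume $\omega\ge\mu$, with $m$ of either sign.

Let $y=r-r_+$, $d=r_+-r_-$ and $L=K-\omega\Delta=K_++2M\omega y$. Write $f_H=e^{i\Theta}g$ with $\p_y\Theta=L/\Delta$. With $D=-i\p_y$, equation \eqref{ode} becomes
\begin{equation}\label{conj}
\big(D\Delta D+LD+DL-P\big)g=0,\qquad P=\omega^2\Delta+2\omega L-\lambda-\mu^2r^2=\kappa^2y^2+P_1y+P_0,
\end{equation}
where $P_0\in\R$ and $P_1=\omega^2d+4M\omega^2-2\mu^2r_+$. Near $y=0$ we have $g=y^\tau h(y)$ with $h$ smooth, $h(0)\neq0$ and $\tau=-2iK_+/d\in i\R\setminus\{0\}$. We extend $g$ by $0$ to $y<0$. The distributions $y_+^{\tau-j}$ obey the usual rules of differentiation and of multiplication by $y$, so \eqref{conj} holds on $\R$. The Fourier transform $\hat g(\zeta)=\int e^{-iy\zeta}g\,dy$ therefore solves
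\[
-\p_\zeta(\zeta^2-\kappa^2)\p_\zeta\hat g+\tfrac i2(b\p_\zeta+\p_\zeta b)\hat g+(2K_+\zeta-P_0)\hat g=0,\qquad b(\zeta)=d\zeta^2+4M\omega\zeta-P_1 .
\]
It follows that
\[
j(\zeta)=b|\hat g|^2-2(\zeta^2-\kappa^2)\Im(\bar{\hat g}\,\p_\zeta\hat g)
\]
is constant on $]-\infty,-\kappa[$.

By the asymptotic expansion at the irregular singular point $y=\infty$, $g$ is the product of a symbol and of $e^{i\kappa y}$ if $\kappa>0$, or of $e^{2i\mu\sqrt{2My}}$ if $\kappa=0$. In both cases the phase in $\hat g(\zeta)$ has derivative $\gtrsim|\zeta|+y^{-1/2}$ for $\zeta\le-\kappa$, $y\geq1$. Integrating by parts, we see that large $y$ contribute a function which is smooth on $]-\infty,-\kappa]$ and rapidly decreasing. The singularity at $y=0$ then gives $|\zeta\hat g|\to c>0$ and $\p_\zeta\hat g=O(\zeta^{-2})$ as $\zeta\to-\infty$. Hence $j=dc^2>0$. On the other hand
\[
b(-\kappa)=2M\mu^2-4M\omega^2-4M\omega\kappa=-2M(\omega+\kappa)^2<0,
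\]
so that $j=b(-\kappa)|\hat g(-\kappa)|^2\le0$. This is a contradiction.
\end{proof}

\subsection{Uniform estimates}
We set $N=\ell+1$ and
\[
\Xi_m=[-2\delta,m\Omega_++2\delta],\qquad \It=[m\Omega_+-2\delta,m\Omega_++2\delta],\qquad \Ir=[\mu-\delta,\mu].
\]
Since $2a\Omega_+<1$ and $m^2\le-\Delta_{S^2}$, we have $A(\omega)+C\simeq1-\Delta_{S^2}$ as forms, for $\omega\in\Xi_m$. By the min-max principle and interpolation,
\begin{equation}\label{ang}
\lambda_{\ell m}(\omega)+C\simeq N^2,\qquad\Big\|\sum_\ell a_\ell Y_{\ell m}(\omega)\Big\|_{H^{\pm1/2}(S^2)}^2\simeq\sum_\ell N^{\pm1}|a_\ell|^2,\qquad\omega\in\Xi_m .
\end{equation}
The next proposition says that, away from $\Ir$, superradiant frequencies are not trapped. For $\mu=0$ this is a key observation of \cite{DRS1}.

\begin{proposition}\label{unif}
Fix $\ell_0$ and a compact interval $\cI\subset\,]r_+,\infty[$. Let $\omega\in\Xi_m\setminus\{\mu,m\Omega_+\}$, and suppose that $\omega\notin\Ir$ or $\ell<\ell_0$. Then the solution with incoming amplitudes $\alpha$ satisfies:
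\begin{enumerate}
\item[i)] $|\beta|\lesssim|\alpha|$ and $\int_\cI\big(N|f|^2+N^{-1}|\p_rf|^2\big)dr\lesssim|\alpha|^2$.
\item[ii)] If $\omega\in\It$ and $\alpha^\infty=0$, this integral is $\lesssim|\nu||\alpha|^2$.
\item[iii)] If $\omega\in\It$ and $\alpha^H=0$, then $N^2|f|+\Delta^{-1}|(\p_s+iK_+)f|\lesssim|\alpha|$ in a fixed neighborhood of $r_+$.
\end{enumerate}
\end{proposition}
After this proposition we decrease $r_1$, if necessary, so that iii) holds for $r\le r_1$.

\begin{proof}
If $\ell$ is bounded, so are $m$ and $\omega$. For $\omega\in\Ir$ we then have $|\beta|=|\alpha|$, $|K_+|\simeq1$ and $f=|K_+|^{-1/2}(\alpha^H\bar f_H+\beta^Hf_H)$. For the other $\omega$ we use \eqref{formula}, \eqref{flux}, Prop.~\ref{nores} and compactness. We may thus assume that $N$ is large and $\omega\notin\Ir$. With a small constant $\epsilon_0$ chosen below, there are three cases:
\[
\text{(a) }\ \omega\ge\epsilon_0N,\qquad\text{(b) }\ \mu<\omega<\epsilon_0N,\qquad\text{(c) }\ \omega<\mu-\delta .
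\]

\emph{Step 1: the shape of $Q$.} Primes denote derivatives in $r$. On bounded sets, $Q$ and its derivatives are $O(N^2)$. Since $\omega K_+\lesssim N$ on $\Xi_m$, we have
\[
Q'(r_+)=4r_+\omega K_+-(r_+-r_-)(\lambda+\mu^2r_+^2)\le-cN^2 .
\]
If $\omega>\mu$, then $Q'''>0$. Hence $Q'$ is convex and has exactly one zero $r_*>r_+$, and $r_*\ge r_++c$. Let $r_{\rm out}$ be the smallest $r\ge C_1$ with $\kappa^2r^2+r\ge C_1N^2$, where $C_1$ is large. As $Q=\kappa^2r^4+2M\mu^2r^3+O(N^2r^2)$, we have $Q,Q'>0$ and \eqref{LGhyp} uniformly for $r\ge r_{\rm out}$. Moreover $Q(r_{\rm out})\lesssim N^C$. In case (a), $r_{\rm out}$ is bounded and $Q(r_{\rm out})\lesssim N^2$.

We claim that there are a fixed $\epsilon>0$ and a bounded $b\geq r_++c$ such that
\begin{equation}\label{shape}
Q\le-cN^2\text{ on }[b-2\epsilon,b+\epsilon],\qquad Q'\le0\text{ on }[r_+,b],\qquad Q'\le-cN^2\text{ on }[r_+,b-\tfrac\epsilon2].
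\end{equation}
In case (a) let $r_K\geq r_+$ be the zero of $K$, or $r_K=r_+$ if $K_+>0$. Then $r_K$ and $K(r_K)$ are bounded, so $Q(r_K+x)\le C+Cx^2N^2-cxN^2$ for small $x>0$. Hence $Q(r_*)\le-cN^2$, and we take $b=r_*$. The convexity of $Q'$ gives \eqref{shape}, and also $Q'\ge cN^2$ for $r\ge b+\frac\epsilon2$.

In cases (b) and (c) we fix $b$ so large that $\cI\subset\,]r_+,b-1[$ and that $\Delta\lambda$ dominates $a^2m^2$ for $r\geq b-1$. Then \eqref{shape} holds if $\epsilon_0$ is small. In case (c) we have moreover $Q<0$ on $[b-2\epsilon,\infty[$ if $b$ is large. In cases (a) and (b), $Q<0$ between $b-2\epsilon$ and the largest zero $r_t$ of $Q$.

\emph{Step 2: rough estimates.} Let $e=|\p_sf|^2+Q|f|^2$, so that $e'=Q'|f|^2$. Set
\[
X_H=e(r_+)=2|K_+|\big(|\alpha^H|^2+|\beta^H|^2\big),\qquad X_\infty=|\alpha^\infty|^2+|\beta^\infty|^2,\qquad B=\sup_{|r-b|\le\epsilon}|f|^2 .
\]
In cases (a) and (b), \eqref{LG} gives $e(r_{\rm out})\simeq Q(r_{\rm out})^{1/2}X_\infty$. On $[r_t,r_{\rm out}]$ we have $|\p_sf|^2\le e\le e(r_{\rm out})$, and $s$ runs over a bounded interval. Hence $|f(r_t)|^2\lesssim N^CX_\infty$.

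We have $\p_s^2|f|^2\ge-2Q|f|^2$, so $|f|^2$ is convex in $s$ where $Q<0$. In all three cases this gives
\[
B\lesssim\int_{b-2\epsilon}^{b-\epsilon}|f|^2dr+N^CX_\infty .
\]
The same differential inequality, the maximum principle and \eqref{ode} give
\begin{equation}\label{agmon}
|f|^2+|\p_sf|^2\lesssim e^{-cN}B\qquad\text{for }|r-b|\le\epsilon/2 .
\end{equation}
Integrating $e'$ over $[r_+,b]$ we find
\begin{equation}\label{mor}
N^2\int_{r_+}^{b-\epsilon/2}|f|^2dr\lesssim X_H+|e(b)|\lesssim X_H+e^{-cN}B .
\end{equation}
Therefore $B\lesssim X_H+N^CX_\infty$, and by \eqref{agmon}
\begin{equation}\label{small}
|\Phi(f)|+e^{-cN}B\lesssim e^{-c'N}(X_H+X_\infty).
\end{equation}
Together with \eqref{flux} this implies $|\beta|\lesssim|\alpha|$.

\emph{Step 3: conclusion.} In case (a) we also integrate $e'$ over $[b,r_{\rm out}]$, where $C_1$ is so large that $\cI\subset\,]r_+,r_{\rm out}[$. With \eqref{agmon}--\eqref{small} we obtain in all cases
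\[
N^2\int_\cI|f|^2dr\lesssim X_H+NX_\infty\lesssim N|\alpha|^2 .
\]
By \eqref{ode}, $\int_\cI|f'|^2$ is bounded by $CN^2\int|f|^2$ over a slightly larger interval. This proves i). If $\alpha^\infty=0$, then $X_\infty=|\Phi(f)|\lesssim e^{-cN}X_H$ and $X_H\lesssim|\nu||\alpha|^2$, which proves ii).

If $\alpha^H=0$, then $X_H=2|K_+\Phi(f)|\lesssim e^{-cN}|\alpha|^2$. By \eqref{mor}, $f$ is $O(e^{-cN})|\alpha|$ in $L^2([r_+,b-\frac\epsilon2],dr)$. Integrating $(\p_s-iK_+)(\p_s+iK_+)f=(K_+^2-Q)f$ from the horizon gives
\[
|(\p_s+iK_+)f|\lesssim N^2\int_{r_+}^r|f|\,dr'\lesssim\Delta^{1/2}e^{-cN}|\alpha| .
\]
A second integration shows that $\sup|f|\lesssim e^{-cN}|\alpha|$ near $r_+$. Inserting this in the first inequality we obtain iii).
\end{proof}

Let $S$ be the operator on $\cF$ which acts by $\alpha\mapsto\beta$ for each $(\omega,\ell,m)$. By \eqref{flux} it preserves $[\cdot,\cdot]$, and its fibers are unitary unless $\mu<\omega<m\Omega_+$. By Prop.~\ref{unif} it is bounded. So is $S^{-1}$, since complex conjugation of $f$ exchanges $\alpha$ and $\bar\beta$. Both preserve $\cD$.

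\section{Wave packets}\label{sec4}
For $\alpha\in\cD$ let $f_{\ell m}(r,\omega)$ be the solution of \eqref{ode} with incoming amplitudes $\alpha_{\ell m}(\omega)$. We denote by $W_-\alpha$ the Cauchy data at $t=0$ of
\begin{equation}\label{packet}
\psi(t)=\frac1{\sqrt{4\pi}}\sum_{\ell,m}\int e^{-i\omega t}f_{\ell m}(r,\omega)Y_{\ell m}(\omega)\,d\omega,
\end{equation}
and we set $W_+=W_-S^{-1}$.

\begin{lemma}\label{asym}
Let $\alpha,\beta\in\cD$. Then $W_\pm\alpha\in\cE\cap\cE^*$, $U(t)W_\pm\alpha=W_\pm e^{-it\omega}\alpha$, and $q(W_\pm\alpha,W_\pm\beta)=[\alpha,\beta]$. As $t\to\pm\infty$, $u(t)=U(t)W_\pm\alpha$ satisfies $u(t)-J_t^\pm\alpha\to0$ in $\cE\cap\cE^*$, and
\begin{equation}\label{lim}
\begin{gathered}
\|\chi_-u(t)\|_\cE\to\||\nu|^{1/2}\alpha^H\|,\qquad\|\chi_+u(t)\|_\cE\to\||\omega|^{1/2}\alpha^\infty\|,\qquad\|\chi_0u(t)\|_\cE\to0,\\
\limsup\|\chi_-u(t)\|_{\cE^*}\lesssim\||\nu|^{-1/2}\alpha^H\| .
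\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
Only finitely many $(\ell,m)$ occur, and $\omega$ stays in a compact set which avoids the thresholds. We insert \eqref{ampl}, with the leading terms multiplied by $\chi_\mp$, in \eqref{packet}. The remainders and their derivatives are $O(\Delta)$ at the horizon and $O(r^{-2})$ at infinity. They define continuous functions of $\omega$ with values in $\cE\cap\cE^*$, since $\|h_0^{-1/2}g\|\lesssim\|r\Delta^{-1/2}g\|$. Their contribution tends to $0$ by the Riemann-Lebesgue lemma.

The leading terms give $J_t^-\alpha+J_t^+S\alpha$, which is rapidly decreasing at both ends for fixed $t$. As $t\to\mp\infty$ the phases in $J_t^\pm$ are non stationary. These profiles then tend to $0$ in $\cE$, and in $\cE^*$ by Lemma \ref{loc} iii).

As $t\to\pm\infty$, the horizon part $\psi^H$ of $J_t^\pm\alpha$ is a plane wave moving to $s=-\infty$. By Plancherel's formula $\|\psi^H\|^2\to\frac12\||\nu|^{-1/2}\alpha^H\|^2$. By stationary phase the part at infinity satisfies $\|\psi^\infty\|^2\to\frac12\||\omega|^{-1/2}\alpha^\infty\|^2$. On $\psi^H$ the operators $i\p_t-k$ and $h_0$ act asymptotically as $\nu$ and $\nu^2$, and on $\psi^\infty$ as $\omega$ and $\omega^2$. This gives the value of $q$ and the first line of \eqref{lim}. The second line follows from Lemma \ref{loc} iii).
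\end{proof}

In particular $\sup_t\|u(t)\|_{\cE\cap\cE^*}$ is finite for $\alpha\in\cD$. We use this below when absorbing terms.

\section{Boundedness of the evolution}\label{sec5}
The aim of this section is to prove the following estimate.

\begin{theorem}\label{bound}
One has $\|W_-\alpha\|_\cK\lesssim\|\alpha\|$ for all $\alpha\in\cD$.
\end{theorem}

\subsection{Reduction to frequency bands}
The sectors are orthogonal, so we fix $m\geq0$. We divide $\R$ into intervals, called \emph{bands}, of which a uniformly bounded number meets any unit interval. Two of them are $\It$ and $\Ir$, the others have length at most $\delta$, and $-2\delta$ is an endpoint. By approximation and weak lower semicontinuity of the norm, we may assume that $\alpha$ vanishes near all endpoints.

Let $u(t)=U(t)W_-\alpha$ and $u_I(t)=U(t)W_-1_I\alpha$. Let $\phi$ be a Schwartz function with $|\phi|\ge1$ on $[0,1]$ and $\hat\phi$ compactly supported. The frequency supports of the $\phi u_I$ have bounded overlap. By Lemma \ref{group} and Plancherel's formula,
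\[
\|u(0)\|_\cK^2\lesssim\int\|\phi(t)u(t)\|_\cK^2dt\lesssim\sum_I\int\|\phi(t)u_I(t)\|_\cK^2dt\lesssim\sum_I\tn{u_I}_\cK^2 .
\]
It therefore suffices to prove $\tn u_\cK\lesssim\|\alpha\|$ when $\alpha$ is supported in a single band $I$. We assume this from now on and set $n_j=|\omega_I-c_j|$ for $j\in\{-,0,+\}$. We have $n_j\gtrsim1$, except if $j=-$ and $I=\It$.

\begin{lemma}\label{conv}
Except if $j=-$ and $I=\It$, one has
\[
\tn{\chi_ju}_\cK^2\lesssim n_j\tn{\chi_j\psi}_\cH^2+\tn\psi_\cI^2 .
\]
In particular, if $I\neq\It$, then $\tn u_\cK^2\lesssim\cN(\psi):=\sum_jn_j\tn{\chi_j\psi}_\cH^2$.
\end{lemma}
\begin{proof}
By \eqref{KG} we have
\[
h_0[\chi_j\psi]=\Re\big(\chi_j\psi\,|\,(i\p_t-k)^2\chi_j\psi\big)+\int\Delta(\chi_j')^2|\psi|^2dr\,dS .
\]
For $j=\pm$ we write $i\p_t-k=(i\p_t-c)-(k-c)$, with $c$ as in Lemma \ref{loc} i). By \eqref{bern} and \eqref{timelike} the first term on the right is at most $Cn_j^2\tn{\chi_j\psi}^2+\frac12h_0[\chi_j\psi]$. For $j=0$ the same bound holds because $|\omega|+|k|\lesssim n_0$. It follows that
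\[
\tn{\chi_ju}_\cE\lesssim n_j\tn{\chi_j\psi}_\cH+\tn\psi_\cI .
\]
We now apply Lemma \ref{loc} ii) to the solution $(i\p_t-c_j)^{-1}\psi$. By \eqref{bern},
\[
\tn{\chi_ju}_{\cE^*}\lesssim n_j^{-1}\big(\tn{\chi_ju}_\cE+\tn\psi_\cI\big).
\]
The product of these two estimates gives the lemma.
\end{proof}

\subsection{Non superradiant bands}
Suppose that $I$ lies outside $\Xi_m$. Then $\omega_I-k$ has a constant sign, $|\omega_I-k|\ge2\delta$, and $|q(u,u)|=\|\alpha\|^2$. We write
\[
q(u,u)=2(\psi|(\omega_I-k)\psi)+2\Re(\psi|(i\p_t-\omega_I)\psi).
\]
By \eqref{bern} the last term is at most $\delta\tn\psi^2$ in modulus. Taking the supremum in $t$, we get $\tn{|\omega_I-k|^{1/2}\psi}^2\lesssim\|\alpha\|^2$. Finally $|\omega_I-k|\gtrsim n_j$ on $\supp\chi_j$, because $\Omega\le(1-c)\Omega_+$ on $\supp\chi_0\cup\supp\chi_+$ and $\Omega\ge c$ on $\supp\chi_-\cup\supp\chi_0$. Hence $\cN(\psi)\lesssim\|\alpha\|^2$.

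\subsection{Superradiant bands without trapping}
Suppose that $I\subset\Xi_m$. If $I=\Ir$, suppose also that $\alpha$ contains only $\ell<\ell_0$, where $\ell_0$ is fixed in Prop.~\ref{trapped} below. By Prop.~\ref{unif} i), \eqref{ang} and Plancherel's formula,
\begin{equation}\label{smooth}
\int_\R\int_\cI\big(\|\psi\|_{H^{1/2}(S^2)}^2+\|\p_r\psi\|_{H^{-1/2}(S^2)}^2\big)dr\,dt\lesssim\|\alpha\|^2 .
\end{equation}
Since $n_0\simeq\jap m$, this gives $n_0\tn\psi_\cI^2\lesssim\|\alpha\|^2$. We integrate Lemma \ref{loc} i) from $t=-\infty$ and use \eqref{lim} and \eqref{smooth}. This yields
\begin{equation}\label{Epm}
\sup_tE_\pm\lesssim\jap{n_\pm}\|\alpha\|^2 .
\end{equation}
Except if $j=-$ and $I=\It$, \eqref{bern} gives $n_j^2\tn{\chi_j\psi}^2\lesssim\sup_tE_j$ for $j=\pm$. By Lemma \ref{conv} it only remains to estimate $\chi_-u$ for $I=\It$. We treat the two components of $\alpha$ separately.

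\emph{Case $\alpha^\infty=0$.} By Prop.~\ref{unif} ii), \eqref{smooth} holds with $\||\nu|^{1/2}\alpha\|^2$ on the right. The same argument then gives
\[
\tn{\chi_-u}_\cE+\tn\psi_\cI\lesssim\||\nu|^{1/2}\alpha\| .
\]
We apply this to $\nu^{-1}\alpha$ and use Lemma \ref{loc} ii). We obtain $\tn{\chi_-u}_{\cE^*}\lesssim\||\nu|^{-1/2}\alpha\|$. Interpolation for the linear map $\alpha\mapsto\chi_-u(t)$ gives $\tn{\chi_-u}_\cK\lesssim\|\alpha\|$.

\emph{Case $\alpha^H=0$.} By \eqref{Epm}, $\tn{\chi_-u}_\cE\lesssim\|\alpha\|$. By Prop.~\ref{unif} iii) we have for $r\le r_1$
\[
f_{\ell m}=\tau_\ell(\omega)e^{-iK_+s}+O(\Delta)|\alpha_{\ell m}|,\qquad|\tau_\ell|\lesssim|\alpha_{\ell m}|,
\]
\[
(\omega-k-i\varpi^{-1}\p_s)f_{\ell m}=(m\Omega_+-k)f_{\ell m}-i\varpi^{-1}(\p_s+iK_+)f_{\ell m}=O(\Delta)|\alpha_{\ell m}| .
\]
We estimate the plane wave by Plancherel's formula in $s$, and the other terms by integrating their norms over $\omega\in\It$. Lemma \ref{loc} iii) then gives $\tn{\chi_-u}_{\cE^*}\lesssim\|\alpha\|$, hence $\tn{\chi_-u}_\cK\lesssim\|\alpha\|$.

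\subsection{The trapped superradiant band}
The remaining case is $I=\Ir$, $m\Omega_+>\mu$, and large $\ell$. Here $\alpha^\infty=0$, $|K_+|\simeq n_-\simeq n_0\simeq m$ and $n_+\simeq1$. Prop.~\ref{unif} does not apply, and we make no attempt to estimate the local energy in $L^2(\R_t)$ uniformly. The next proposition completes the proof of Thm.~\ref{bound}.

\begin{proposition}\label{trapped}
There is $\ell_0$ such that $\cN(\psi)\lesssim\|\alpha\|^2$ if $m\Omega_+>\mu$ and if $\alpha\in\cD$ is supported in $\Ir$ and contains only $\ell\ge\ell_0$.
\end{proposition}
\begin{proof}
In Steps 1--4 we assume that $\alpha$ contains a single $\ell$, which is large. We fix $r_3\ge r_2+1$ with $\Delta(r_3)\ge2a^2$.

\emph{Step 1: an exponential bound.} Let $G=|\p_sf|^2+(K_+^2+\ell^2\Delta)|f|^2$. Since $|\beta|=|\alpha|$, we have $G(r_+)\simeq m|\alpha|^2$. For $r\le r_3$ we have $Q-K_+^2=O(\ell^2\Delta)$ and $|K_+|\gtrsim1$, so that
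\[
|\p_sG|\lesssim\ell^2\Delta\big(|f||\p_sf|+|f|^2\big)\lesssim\ell\Delta^{1/2}G .
\]
By Gronwall's lemma,
\begin{equation}\label{gron}
|\p_sf|^2+m^2|f|^2\lesssim m|\alpha|^2\exp\big(C\ell\sqrt{r-r_+}\big),\qquad r\le r_3 .
\end{equation}

\emph{Step 2: time average.} Let $E(t;r',r'')$ be the part of $\|\p_t\psi\|^2+h_0[\psi]-\|k\psi\|^2$ which comes from $r'<r<r''$. By \eqref{timelike} its density is positive and equivalent to that of $\|u\|_\cE^2$ for $r\ge r_2$. The energy identity reads
\begin{equation}\label{Tflux}
\p_tE(t;r',\infty)=-2\Re\int_{S^2}\overline{\p_t\psi}\,\p_s\psi\,dS\,\Big|_{r=r'} .
\end{equation}
Let $r_\ell=r_++\ell^{-2}$. By Lemma \ref{asym}, $E(t;r_\ell,\infty)\to0$ as $t\to-\infty$. By \eqref{gron} and Plancherel's formula, the $L^2(\R_t\times S^2)$ norms of $\p_t\psi$ and $\p_s\psi$ at $r=r_\ell$ are $O(m^{-1/2})\|\alpha\|$ and $O(m^{1/2})\|\alpha\|$. Hence
\[
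\sup_t|E(t;r_\ell,\infty)|\lesssim\|\alpha\|^2 .
\]
Set $y(r)=\tn{\psi(\cdot,r)}_{L^2(S^2)}$. Again by \eqref{gron}, there is a constant $A$ such that, with $T=e^{A\ell}$,
\[
\int_\R|E(t;r_\ell,r_3)|\,dt\lesssim T\|\alpha\|^2,\qquad y(r_3)\lesssim T\|\alpha\| .
\]
Consequently \emph{every time interval of length $T$ contains a time at which $E(t;r_3,\infty)\lesssim\|\alpha\|^2$.}

\emph{Step 3: tunnelling is slower than $T$.} We fix $r_4$ so large that $(r_4-1)/r_3$ and $r_4^2/(r_4+1)$ both exceed $e^{8A}$. From now on constants may depend on $r_4$. Let $Z=\sup_tE(t;r_4,\infty)$, which is finite. By the trace inequality, $y(r_4^2)\lesssim Z^{1/2}$.

The function $\psi$ solves $\p_s^2\psi+Q(r,i\p_t)\psi=0$. By perturbation theory $\lambda_{\ell m}(\omega)-\ell(\ell+1)+2am\omega$ is bounded in $C^2$ near $\Ir$. By \eqref{bern} we therefore have on $[r_3,r_4^2]$
\[
\tn{\p_s^2\psi-V\psi}_{L^2(S^2)}\lesssim\ell\,y,\qquad V=\Delta\ell(\ell+1)-a^2m^2\ge\tfrac12\ell^2\Delta .
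\]
For $|\tau|=\ell/4$ we have $\p_s^2r^\tau\le\frac14\ell^2\Delta\,r^\tau$. We claim that
\begin{equation}\label{maxp}
y(r)\le w(r):=(r/r_3)^{-\ell/4}y(r_3)+(r/r_4^2)^{\ell/4}y(r_4^2),\qquad r_3\le r\le r_4^2 .
\end{equation}
Otherwise $y-w$ has a positive maximum at an interior point $r'$. Choose a linear functional $\Lambda$ of norm $1$ on $L^\infty(\R_t;L^2(S^2))$ with $\Lambda\psi(\cdot,r')=y(r')$. Then $\Re\Lambda\psi-w$ also has a maximum at $r'$. But at this point $\p_s^2\Re\Lambda\psi\ge(V-C\ell)y>\frac14\ell^2\Delta w\ge\p_s^2w$, a contradiction.

By \eqref{maxp} and the choice of $r_4$, we have $y(r)\lesssim T^{-1}(\|\alpha\|+Z^{1/2})$ for $|r-r_4|\le1$. The equation gives the same bound for $\p_s\psi$ at $r_4$, with an extra factor $\ell^2$. By \eqref{Tflux},
\[
|\p_tE(t;r_4,\infty)|\lesssim\ell^2T^{-2}(\|\alpha\|^2+Z).
\]
Since $E(t;r_4,\infty)\le E(t;r_3,\infty)$, Step 2 now gives $Z\lesssim\|\alpha\|^2+\ell^2T^{-1}(\|\alpha\|^2+Z)$. For large $\ell$ we conclude that
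\begin{equation}\label{outer}
\tn{1_{r>r_4}\psi}_\cH^2\lesssim Z\lesssim\|\alpha\|^2 .
\end{equation}

\emph{Step 4: the inner region.} The total charge is $-\|\alpha\|^2$, and the charge in $r>r_4$ is $O(Z)$. Hence the charge in $r<r_4$ is $O(\|\alpha\|^2)$ at all times. With $X=\tn{1_{r<r_4}\psi}_\cH^2$, \eqref{bern} gives
\begin{equation}\label{inner}
\int_{r<r_4}(k-\omega_I)|\psi|^2\gamma\,dr\,dS\le C\|\alpha\|^2+\tfrac\delta2X .
\end{equation}
There are $r_5>r_+$ and $m_0$ such that $k-\omega_I\ge\max(4\delta,cm)$ for $r\le r_5$, and also for $r\le r_4$ if $m\ge m_0$. If $m<m_0$, we take the scalar product of $\p_s^2\psi+Q(r,i\p_t)\psi=0$ with $\psi$ in $L^2(\{r<r_4\},ds\,dS)$. The boundary term is $O(\|\alpha\|^2)$ by Step 3, and $Q+\Delta\ell(\ell+1)$ is a bounded multiplier. We get
\[
\ell^2\int_{r<r_4}|\psi|^2dr\,dS\lesssim X+\|\alpha\|^2,
\]
so that the region $r_5<r<r_4$ can be absorbed in \eqref{inner} when $\ell$ is large. In both cases $mX\lesssim\|\alpha\|^2$. With \eqref{outer} this means that $\tn\psi_*\lesssim\|\alpha\|$, where
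\[
\|\psi\|_*^2=\int\big(m1_{r<r_4}+1_{r>r_4}\big)|\psi|^2\,\frac{r^4}{\Delta}\,dr\,dS .
\]

\emph{Step 5: summation over $\ell$.} Write $\psi=\sum_{\ell\geq\ell_0}\psi_\ell$ with $\psi_\ell=Y_{\ell m}(i\p_t)g_\ell$, where $g_\ell(t,r)$ is scalar. Up to a scalar, $A(\omega)$ is a bounded perturbation of $-\Delta_{S^2}$, whose eigenvalue $\ell(\ell+1)$ is at distance $\geq2\ell$ from the others. Hence $Y_{\ell m}(\omega)-Y_{\ell m}(\mu)$ is $O(\ell^{-1})$ in $C^2$ near $\Ir$, with values in $L^2(S^2)$. By \eqref{bern},
\[
\tn{\psi_\ell-g_\ell Y_{\ell m}(\mu)}_*\lesssim\ell^{-1}\tn{g_\ell}_*,\qquad\text{hence}\qquad\tn{g_\ell}_*\lesssim\tn{\psi_\ell}_*\lesssim\|\alpha_{\ell m}\| .
\]
The terms $g_\ell Y_{\ell m}(\mu)$ are orthogonal. Therefore
\[
\cN(\psi)^{1/2}\lesssim\tn\psi_*\lesssim\Big(\sum_\ell\|\alpha_{\ell m}\|^2\Big)^{1/2}+\sum_\ell\ell^{-1}\|\alpha_{\ell m}\|\lesssim\|\alpha\| .\qedhere
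\]
\end{proof}

\section{Asymptotic completeness}\label{sec6}
We extend $W_\pm$ to $\cF$ by continuity. By \eqref{formula}, formula \eqref{packet} remains valid in the sense of distributions if $\alpha$ contains a single $(\ell,m)$ and has compact support avoiding $\pm\mu$. In this section $m\in\Z$ is fixed, and constants may depend on $m$ and $\ell$.

\subsection{A resolvent estimate}
\begin{lemma}\label{half}
Let $z$ stay in a bounded subset of $\C\setminus\R$. Let $w\in D(h_0)$ be such that $p(z)w$ is supported in a fixed compact set. Then for some fixed compact interval $\cI$,
\[
\|(w,(z-k)w)\|_\cK\lesssim|\Im z|^{-1/2}\|w\|_{H^1(\cI\times S^2)} .
\]
\end{lemma}
\begin{proof}
We move $r_1$ and $r_2$ so that $p(z)w=0$ near $\supp\chi_\pm$. Let $u=(w,(z-k)w)$, $l=\|w\|_{H^1(\cI\times S^2)}$ and $n=|z-m\Omega_+|\geq|\Im z|$. We apply Lemma \ref{loc} to $\psi=e^{-izt}w$, for which $dE_\pm/dt=2\Im z\,E_\pm$. We obtain
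\[
\|\chi_+u\|_\cE^2\lesssim\frac{l^2}{|\Im z|},\qquad\|\chi_-u\|_\cE^2\lesssim\frac{n\,l^2}{|\Im z|},\qquad\|\chi_-u\|_{\cE^*}\lesssim\frac{\|\chi_-u\|_\cE+l}n .
\]
For $\chi_0u$ and $\chi_+u$ the norm of $\cE$ dominates that of $\cE^*$. The lemma follows from $\|\cdot\|_\cK^2\le\|\cdot\|_\cE\|\cdot\|_{\cE^*}$.
\end{proof}

\subsection{Completeness of scattering states and modes}
\begin{proposition}\label{total}
If $v\in\cK$ is $q$-orthogonal to $\Ran W_-$ and to all modes, then $v=0$.
\end{proposition}
\begin{proof}
We may assume that $v$ lies in the sector $m$. For $G\in L^2(\Sigma)$ of compact support in this sector, we set
\[
F_G(z)=q\big(v,R(z)(0,\gamma^{-1}G)\big).
\]
The singular Laurent coefficients of $R(z)$ take their values in the span of the modes, so $F_G$ is holomorphic in $\C\setminus\R$. We will show that $F_G$ is entire.

Fix a large $L$. Up to a scalar, $A(z)$ is a bounded holomorphic perturbation of $-\Delta_{S^2}$, and it has simple eigenvalues for real $z$. Hence there is a complex neighborhood $\cU$ of $[-L,L]$ in which all $\lambda_{\ell m}(z)$, $Y_{\ell m}(z)$ and the Riesz projections $\Pi_\ell(z)$ are holomorphic. As the spectral gaps tend to infinity, $\sum_{\ell\le n}\Pi_\ell(z)\to1$ strongly, uniformly on $\cU$. Write $\Pi_\ell(z)G=g(z,r)Y_{\ell m}(z)$, and let $F(z)$ be defined as $F_G(z)$ with $G$ replaced by $\Pi_\ell(z)G$. Then
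\[
F(z)=q(v,X(z)),\qquad X(z)=\big(w_zY_{\ell m}(z),(z-k)w_zY_{\ell m}(z)\big),
\]
where for $\Im z>0$
\begin{equation}\label{green}
w_z(r)=-\Wr(z)^{-1}\int f_H(\min(r,r'),z)\,f_\infty(\max(r,r'),z)\,g(z,r')\,dr' .
\end{equation}
Here $f_\infty$ is the solution which decreases at infinity. For $\Im z<0$ the kernel is the complex conjugate of the one at $\bar z$.

\emph{Step 1: $F$ is holomorphic near every real $\omega_0\ne\pm\mu$ in $\cU$.} Near $\omega_0$ the Jost solutions are continuous up to the real axis, and $\Wr\ne0$ by Prop.~\ref{nores}. Hence $w_z$ is bounded in $H^1_{\rm loc}$ and has boundary values $w_{\omega\pm i0}$. By Lemma \ref{half}, $\|X(z)\|_\cK\lesssim|\Im z|^{-1/2}$.

Let $\Gamma$ be a small rectangle which crosses the real axis at $\omega'<\omega''$. The integral $\oint_\Gamma X(z)dz$ converges in $\cK$. As a distribution, it is by Cauchy's theorem the Cauchy data at $t=0$ of
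\[
\int_{\omega'}^{\omega''}e^{-i\omega t}\big(w_{\omega-i0}-w_{\omega+i0}\big)Y_{\ell m}(\omega)\,d\omega .
\]
The jump solves \eqref{ode}, decreases at infinity if $|\omega|<\mu$, and has bounded incoming amplitudes. So $\oint_\Gamma X\,dz\in\Ran W_-$, and $\oint_\Gamma F\,dz=0$. Since $|F|\lesssim|\Im z|^{-1/2}$, the primitives of $F$ in the two half planes are continuous up to the real axis. We have just shown that their boundary values differ by a constant. By Morera's theorem $F$ is holomorphic near $\omega_0$.

\emph{Step 2: the singularities at $\pm\mu$ are removable.} By symmetry we consider $\mu$. We know that $F$ is holomorphic in a punctured disc around $\mu$. If this disc is small and $r_0$ is large, then $\Im Q>0$ for $r\ge r_0$ and $\Im z>0$, because $\p_zQ=2zr^4+O(r^2)$. Thus
\[
\Im(\bar f_\infty\p_sf_\infty)(r_0)=\int_{r_0}^\infty\Im Q\,|f_\infty|^2\frac{dr}\Delta>0 .
\]
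We may therefore normalize $f_\infty$ by $(\p_sf_\infty+if_\infty)(r_0)=1$, and then $|f_\infty(r_0)|,|\p_sf_\infty(r_0)|\le1$. With this choice $f_\infty(r,z)$ and $\Wr(z)$ are bounded holomorphic functions in the upper half disc, locally uniformly in $r$. By \eqref{green} and Lemma \ref{half},
\begin{equation}\label{Fb}
|F(z)|\lesssim|\Im z|^{-1/2}|\Wr(z)|^{-1}
\end{equation}
there, and the corresponding bound holds in the lower half disc.

In the sector $0\le\arg(z-\mu)\le7\pi/8$ we have $|Q|\simeq|z-\mu|r^4+r^3$ for $r\geq r_0$. So \eqref{LGhyp} holds uniformly, and $f_\infty(\cdot,z)$ converges to a non zero multiple of $f_\infty(\cdot,\mu)$ as $z\to\mu$ in this sector. By Prop.~\ref{nores}, $|\Wr(z)|\gtrsim1$ there, near $\mu$. The mean value inequality and \eqref{Fb} give
\begin{equation}\label{sector}
|F(z)|\lesssim|z-\mu|^{-1/2}\qquad\text{for }|\arg(z-\mu)|\le5\pi/6 .
\end{equation}
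Next, if $\phi\not\equiv0$ is bounded and holomorphic in the unit disc, then $\log|\phi|$ is integrable for the area measure, by Jensen's formula. By a conformal map, $\log|\Wr|$ is integrable on the half disc near $\mu$. By \eqref{Fb}, $\log^+|F|$ is then integrable near $\mu$. The mean value inequality on the disc of center $z$ and radius $|z-\mu|/2$ gives
\[
|F(z)|\le\exp\big(C|z-\mu|^{-2}\big).
\]
The sector not covered by \eqref{sector} has opening $\pi/3<\pi/2$. By the Phragm\'en-Lindel\"of theorem $(z-\mu)F(z)$ is bounded in it. So $F$ has at most a simple pole at $\mu$, and by \eqref{sector} the residue vanishes.

\emph{Step 3: conclusion.} Take a rectangle in $\cU$ with vertical sides on $\Re z=\pm L$, whose horizontal sides contain no eigenvalue. By Steps 1 and 2, the functions $F_n$ obtained by replacing $G$ by $\sum_{\ell\le n}\Pi_\ell(z)G$ are holomorphic near this rectangle. By \eqref{poly}, $(z^2-L^2)^{n_0}F_n$ converges to $(z^2-L^2)^{n_0}F_G$ uniformly on its boundary, for some fixed $n_0$. By the maximum principle $F_G$ extends holomorphically to its interior. As $L$ is arbitrary, $F_G$ is entire.

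By \eqref{poly} and the mean value inequality for $\log|F_G|$, $F_G$ is polynomially bounded. It tends to $0$ along the imaginary axis, so $F_G=0$. By uniqueness of the Laplace transform, $q(U(-t)v,(0,\gamma^{-1}G))=0$ for all $t$ and $G$. Thus the solution with data $v$ vanishes identically.
\end{proof}

\subsection{Proof of Thm.~\ref{main}}
By Thm.~\ref{bound} and the boundedness of $S^{\pm1}$, the operators $W_\pm$ are bounded and have the same range. The identities of Lemma \ref{asym} extend to $\cF$. Let $W_\pm^\sharp:\cK\to\cF$ be the bounded operator defined by $[\alpha,W_\pm^\sharp u]=q(W_\pm\alpha,u)$. Then $W_\pm^\sharp W_\pm=1$, which gives the lower bound in i). Moreover $\Pi=W_-W_-^\sharp$ is a bounded projection on $\Ran W_-$. Its kernel is the $q$-orthogonal of $\Ran W_-$, and $q$ identifies this kernel with its own adjoint.

Let $v$ be a mode. Then $U(t)v$ decreases exponentially in one direction of time. Since $q(v,u)=q(U(t)v,U(t)u)$, the solution $U(t)u$ grows exponentially in this direction whenever $q(v,u)\ne0$. On $\Ran W_-$ the evolution is uniformly bounded by i), so $\Kp\subset\ker\Pi$. By Prop.~\ref{total} and the Hahn-Banach theorem, $\Kp=\ker\Pi$. Hence $\Ks=\Ran\Pi=\Ran W_\pm$, which proves ii) and iii).\qed

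\section{Growth of the energy}\label{sec7}
\subsection{Proof of Thm.~\ref{energy} i)}
By \eqref{H0} we have on the sector $m$
\[
\|Hu\|_\cK+\jap m\|u\|_\cK\simeq\|(|H_0|+\jap m)u\|_\cK .
\]
The operator $U(t)\Pi$ commutes with $H$ and is uniformly bounded on $\cK$. It is therefore uniformly bounded for this norm. By interpolation it is uniformly bounded for the norm
\[
\|(|H_0|+\jap m)^{1/2}u\|_\cK\simeq\|u\|_\cE+\jap m^{1/2}\|u\|_\cK .
\]
It remains to sum over $m$.\qed

\subsection{Proof of Thm.~\ref{energy} ii) and iii)}
Let $\ell=m$ be large. We use waves on bound orbits which rotate against the black hole.

\emph{Step 1: a quasimode.} Fix $r_0\ge r_2$ large. For $|\omega+\mu|\le\delta$ we have $Q\le-cm^2$ on $[r_0,r_0+3]$. For $\omega=-\mu+\delta/2$ we have $Q<0$ on $[r_0,\infty[$, so $f_\infty$ has no zero there. For $\omega=-\mu+m^{-3}$ we have $Q\ge cr^3$ on $[Cm^2,2Cm^2]$, if $C$ is large. This interval has length $\simeq m^{-2}$ in the variable $s$, so $f_\infty$ vanishes in it by Sturm's theorem. The zeros of $f_\infty$ are simple, and they stay bounded as $\omega$ varies between these two values. Hence there is
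\[
\omega_m\in[-\mu+m^{-3},-\mu+\delta/2]\qquad\text{with}\qquad f_\infty(r_0,\omega_m)=0 .
\]
Let $\chi=0$ for $r\le r_0$ and $\chi=1$ for $r\ge r_0+1$. Let $w=\chi f_\infty Y_{mm}(\omega_m)$, normalized by $\|w\|_\cH=1$, and let $v_m=(w,(\omega_m-k)w)$. Since $f_\infty$ vanishes at $r_0$ and $Q\le-cm^2$, the values of $f_\infty$ and $f_\infty'$ on $[r_0,r_0+1]$ are exponentially small compared with the values of $f_\infty$ on $[r_0+2,r_0+3]$. Therefore
\[
(H-\omega_m)v_m=(0,p(\omega_m)w)=O(e^{-cm})\qquad\text{in }\cE\cap\cK .
\]
In particular $h_0[w]=\|(\omega_m-k)w\|^2+O(e^{-cm})$. With \eqref{timelike} and Lemma \ref{loc} iii) this gives $\|v_m\|_\cE+\|v_m\|_\cK\lesssim1$. As $k>0$, we also have $q(v_m,v_m)\le2\omega_m\le-\mu$.

\emph{Step 2: removing the modes.} Let $\phi(z)=(\delta^2-(z+\mu)^2)^n$ with $n$ large and fixed, and
\[
B=\frac1{2\pi i}\oint_{|z+\mu|=\delta}\phi(z)(z-H)^{-1}dz .
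\]
By \eqref{poly}, $B$ is bounded on the sector $m$ of $\cE$ and of $\cK$, with norm $O(m^C)$. The non real eigenvalues in this sector lie in $\Re z\ge0$, so $B$ vanishes on the modes. It acts on $\Ran W_\pm$ as multiplication by $\phi(\omega)1_{|\omega+\mu|<\delta}$. By Thm.~\ref{main},
\[
u_m:=\phi(\omega_m)^{-1}Bv_m=W_\pm\beta_\pm,
\]
where $\beta_\pm$ is supported in $|\omega+\mu|\le\delta$. These frequencies are not superradiant. By the resolvent identity and \eqref{poly}, both $u_m-v_m$ and $(H-\omega_m)u_m$ are $O(e^{-cm})$ in $\cE\cap\cK$. Thus
\[
\|u_m\|_\cE+\|u_m\|_\cK\lesssim1,\qquad\|\beta_\pm\|^2\ge|q(u_m,u_m)|\gtrsim1,\qquad\|(\omega-\omega_m)\beta_\pm\|\lesssim e^{-cm} .
\]

\emph{Step 3: the energy at the horizon.} By the last two estimates, $\beta_\pm$ has norm $\gtrsim1$ on the interval $|\omega-\omega_m|<m^{-3}/2$, which is contained in $]-\mu,0[$. We can therefore choose $\alpha\in\cD$ in the sector $m$, supported in this interval, with $\|\alpha\|=1$ and $|[\alpha,\beta_\pm]|\gtrsim1$. For this $\alpha$ we have $\alpha^\infty=0$ and $|\nu|\simeq m$. By \eqref{lim} and Lemma \ref{loc} iii),
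\[
\limsup_{t\to\pm\infty}\|U(t)W_\pm\alpha\|_{\cE^*}\lesssim m^{-1/2}.
\]
On the other hand, for all $t$,
\[
1\lesssim|q(U(t)W_\pm\alpha,U(t)u_m)|\le\|U(t)W_\pm\alpha\|_{\cE^*}\|U(t)u_m\|_\cE .
\]
This proves ii). For iii) take $u=\sum m^{-1}u_m$, the sum running over large $m$. The sectors are orthogonal, so $u\in\Ks\cap\cE$, and by Fatou's lemma $\liminf_{t\to\pm\infty}\|U(t)u\|_\cE^2\gtrsim\sum m^{-1}=\infty$.\qed

\begin{thebibliography}{AMPW}
\bibitem[AMPW]{AMPW} L. Andersson, S. Ma, C. Paganini, B. F. Whiting, \emph{Mode stability on the real axis}, J. Math. Phys. 58 (2017), 072501.
\bibitem[Ba]{Ba} A. Bachelot, \emph{Asymptotic completeness for the Klein-Gordon equation on the Schwarzschild metric}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 61 (1994), 411--441.
\bibitem[DRS1]{DRS1} M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III: the full subextremal case $|a|<M$}, Ann. of Math. 183 (2016), 787--913.
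\bibitem[DRS2]{DRS2} M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, \emph{A scattering theory for the wave equation on Kerr black hole exteriors}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 371--486.
\bibitem[DK]{DK} J. Dimock, B. S. Kay, \emph{Classical and quantum scattering theory for linear scalar fields on the Schwarzschild metric I}, Ann. Physics 175 (1987), 366--426.
\bibitem[Dy]{Dy} S. Dyatlov, \emph{Quasi-normal modes and exponential energy decay for the Kerr-de Sitter black hole}, Comm. Math. Phys. 306 (2011), 119--163.
\bibitem[GGH1]{GGH1} V. Georgescu, C. G\'erard, D. H\"afner, \emph{Asymptotic completeness for superradiant Klein-Gordon equations and applications to the De Sitter-Kerr metric}, J. Eur. Math. Soc. 19 (2017), 2371--2444.
\bibitem[GGH2]{GGH2} V. Georgescu, C. G\'erard, D. H\"afner, \emph{Resolvent and propagation estimates for Klein-Gordon equations with non-positive energy}, J. Spectr. Theory 5 (2015), 113--192.
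\bibitem[Ha]{Ha} D. H\"afner, \emph{Sur la th\'eorie de la diffusion pour l'\'equation de Klein-Gordon dans la m\'etrique de Kerr}, Dissertationes Math. 421 (2003).
\bibitem[HN]{HN} D. H\"afner, J.-P. Nicolas, \emph{Scattering of massless Dirac fields by a Kerr black hole}, Rev. Math. Phys. 16 (2004), 29--123.
\bibitem[Hi]{Hi} P. Hintz, \emph{Mode stability for the Klein-Gordon equation on subextremal Kerr-de Sitter spacetimes}, arXiv:2608.25868.
\bibitem[Ho]{Ho} L. N. Howard, \emph{Note on a paper of John W. Miles}, J. Fluid Mech. 10 (1961), 509--512.
\bibitem[Ol]{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem[PV]{PV} O. Petersen, A. Vasy, \emph{Dual modes in Kerr spacetimes and the Whiting transform: mode stability revisited}, arXiv:2608.26034.
\bibitem[SR1]{SR1} Y. Shlapentokh-Rothman, \emph{Exponentially growing finite energy solutions for the Klein-Gordon equation on sub-extremal Kerr spacetimes}, Comm. Math. Phys. 329 (2014), 859--891.
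\bibitem[SR2]{SR2} Y. Shlapentokh-Rothman, \emph{Quantitative mode stability for the wave equation on the Kerr spacetime}, Ann. Henri Poincar\'e 16 (2015), 289--345.
\bibitem[TdC]{TdC} R. Teixeira da Costa, \emph{Mode stability for the Teukolsky equation on extremal and subextremal Kerr spacetimes}, Comm. Math. Phys. 378 (2020), 705--781.
\bibitem[Wh]{Wh} B. F. Whiting, \emph{Mode stability of the Kerr black hole}, J. Math. Phys. 30 (1989), 1301--1305.
\end{thebibliography}
\end{document}
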